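\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{{\rm i}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\al}{\alpha}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Limit Shapes of the Twenty-Vertex Model]{Limit Shapes of the Twenty-Vertex Model on Rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit shape of the Twenty-Vertex (20V) model on an arbitrary rectangle with a constant density of paths along each side, for all integrable weights of the disordered regime. We first compute the surface tension at every slope, by inserting a thin strip of triangular lattice into a six-vertex model whose Bethe roots are real. The limit shape is then given by a minimax formula involving the solution of one linear Dirichlet problem. For the domain wall boundary conditions DWBC1 and 2, this yields the height function throughout the liquid region, whose boundary is the curve predicted by Debin, Di Francesco and Guitter. We also obtain the limit shape and arctic curve for DWBC3 on the square, a case left open by these authors. With uniform weights this last curve is not algebraic: its main portion is an arc of cycloid.
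\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The 20V model and its height function}
\label{sec:model}
The Twenty-Vertex (20V) model \cite{Kel} is the ice model on the triangular lattice: every edge carries an arrow, and three of the six arrows at each node point inwards. We use the conventions of \cite{DDG}. The lattice is $\mathbb Z^2$ with its horizontal, vertical and Northwest--Southeast diagonal lines. An edge is \emph{occupied} if its arrow points East, Southeast or South, and \emph{empty} otherwise.

The integrable weights depend on three angles with $0<\eta<\lambda<\pi-\eta$ and $|\mu|<\lambda-\eta$. We set
\[
\gamma=\pi-2\eta,\quad \al=\frac\pi\gamma,\quad u_1=\lambda-\eta,\quad u_2=\frac{\lambda-\eta-\mu}2,\quad u_3=\frac{\lambda-\eta+\mu}2,
\]
and give the vertical, diagonal and horizontal lines the \emph{rapidities} $\theta_v=0$, $\theta_d=u_3$, $\theta_h=u_1$. Two lines whose rapidities differ by $u$ cross with the six-vertex (6V) weights
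\begin{equation}
a=\sin(\gamma-u),\qquad b=\sin u,\qquad c=\sin\gamma .
\label{eq:abc}
\end{equation}
The weight is $a$ if the four edges are in the same state, $b$ if one line is occupied and the other empty, and $c$ if a path turns. The weight of a 20V node is obtained by pulling its three lines apart and summing over the inner edges of the resulting triangle. By the Yang--Baxter equation, the two ways of doing this agree. These are all the weights considered in \cite{DDG}. They are uniform for $\eta=\pi/8$, $\lambda=5\pi/8$, $\mu=0$.

The \emph{height function} lives on the faces. When an edge is crossed upwards or rightwards, it changes by $+\frac12$ if the edge is empty and by $-\frac12$ if it is occupied. Its macroscopic slopes fill the hexagon
\[
\cN=\{(p,q):\ |p|\le1,\ |q|\le 1,\ |p-q|\le1\},
\]
whose vertices are the six frozen phases of \cite{DDG}. Consider the model on a domain $nD$ with fixed boundary heights, and let $h_n$ be its height function. We call $h$ the \emph{limit shape} if for each $\epsilon>0$ there is $C>0$ such that, for large $n$,
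\[
{\rm Prob}\Big(\sup_{X\in D}\big|n^{-1}h_n(nX)-h(X)\big|>\epsilon\Big)\le e^{-Cn^2}.
\]

Three domain wall boundary conditions on the $n\times n$ square were introduced in \cite{DFG}. For DWBC1 and DWBC2, which differ by two corner edges, all edges of the left and bottom sides are occupied and those of the other sides are empty. For DWBC3, only the horizontal edges of the left side and the vertical edges of the bottom side are occupied. On the boundary of $[0,1]^2$, the rescaled heights are $|x+y-1|$ and $\max(0,x+y-1)$ respectively.

\subsection{Limit shapes and tangent planes: generalities}
Limit shapes minimize the integral of a surface tension $\sigma(\nabla h)$ \cite{CKP,LT}. For dimer models this problem can be solved in many polygons \cite{KO}. Away from free fermions, most work has dealt with the \emph{arctic curve}, which bounds the liquid region. For the domain wall 6V model, this curve was predicted in \cite{CP} and rederived by the tangent method in \cite{CS}. It was proved in \cite{Agg} for uniform weights and in \cite{LZ} for $c\ge\max(a,b)$. The tangent method gave predictions for the 20V model with DWBC1 and 2 in \cite{DDG}, and on a quadrangle in \cite{DF}. It requires an exact refined partition function, and for lack of one the square with DWBC3 was left open in \cite[Section 8.3]{DDG}. It also says nothing about the interior of the liquid region.

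Kenyon and Prause \cite{KP1,KP2} proposed to construct limit shapes as envelopes of planes whose coefficients solve a linear equation ${\rm div}(\kappa\nabla\,\cdot)=0$. Bufetov and Obukhov \cite{BO} recently carried this out for the uniform domain wall 6V model, where $\Delta=\cos2\eta=\frac12$. Bufetov \cite{Buf} announced the extension to $-1<\Delta\le\frac12$ and $\Delta<-1$. Our conductivity $\kappa$ and our functions $S$ and $W_\gamma$ are the ones appearing in these two papers. The description of the height as a critical value, and its verification by a conjugate field, are also found in \cite{KP1,BO}. For earlier Bethe Ansatz computations of the 6V surface tension, see \cite{RS,GBDJ,KRS}.

Here we solve the 20V model for all the weights above, on every rectangle whose boundary height is affine along each side. This covers all $|\Delta|<1$, including the uniform 20V model, which has $\Delta=1/\sqrt2$. There are two main ingredients. The first is an auxiliary family of lines, in the spirit of Baxter's $Z$-invariance \cite{Bax}. By tuning its rapidity we reach every slope from \emph{real} Bethe roots, so no global analysis of complex root contours is needed. The second is a perturbation of the boundary data which makes the whole rectangle liquid. It allows us to identify the minimizer without knowing its frozen regions in advance. No formula for a partition function is used.

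\subsection{Plan of the paper}
Section~\ref{sec:kappa} introduces the $\kappa$-harmonic functions of the model, and Section~\ref{sec:crit} counts their critical points. The surface tension is computed in Section~\ref{sec:tension} (Theorem~\ref{thm:sigma}). Section~\ref{sec:rect} contains our main result, the limit shape of a rectangle (Theorem~\ref{thm:main}). It is made explicit in Section~\ref{sec:DW} for the three domain wall boundary conditions (Theorem~\ref{thm:DW}), and the cycloid appears in Theorem~\ref{thm:cycloid}. Section~\ref{sec:conclusion} lists what remains open. The variational principle and the Bethe Ansatz estimates are proved in Appendices~\ref{app:var} and~\ref{app:bethe}.

\section{The $\kappa$-harmonic functions of the model}
\label{sec:kappa}

\subsection{Dressed functions}
For $0<a<\pi$, let
\[
K_a(x)=\frac1\pi\,\frac{\sin2a}{\cosh2x-\cos2a},\qquad
\Theta_a(x)=\int_0^xK_a=\frac1{2\pi\ii}\log\frac{\sin(a+\ii x)}{\sin(a-\ii x)} .
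\]
The Fourier transform of $K_a$ is $\widehat K_a(\omega)=\sinh((\frac\pi2-a)\omega)/\sinh(\frac\pi2\omega)$. The kernel $K=K_\gamma$ has a constant sign and $\|K\|_1=|1-2\gamma/\pi|<1$. For $B>0$, write $\langle f,g\rangle=\int_{-B}^Bfg$, and define the \emph{dressed} function $f^B$ by
\[
f^B(x)+\langle K(x-\cdot),f^B\rangle=f(x).
\]
Then $f^B(x)=f(x)-\langle R(x,\cdot),f\rangle$ for a symmetric kernel $R$. The Neumann series gives $|R(x,y)|\le Ce^{-|x-y|/C}$ uniformly in $B$. Differentiating the equation yields
\begin{align*}
\partial_Bf^B&=-R(\cdot,B)f^B(B)-R(\cdot,-B)f^B(-B),\\
(f^B)'&=(f')^B+R(\cdot,B)f^B(B)-R(\cdot,-B)f^B(-B),
\end{align*}
from which we get the classical endpoint identities
\begin{align}
\langle f',g^B\rangle+\langle g',f^B\rangle&=f^B(B)g^B(B)-f^B(-B)g^B(-B),\label{eq:id1}\\
\partial_B\langle f,g^B\rangle&=f^B(B)g^B(B)+f^B(-B)g^B(-B),\label{eq:id2}\\
\partial_B\big[f^B(B)\big]&=(f')^B(B)-2R(B,-B)f^B(-B).\label{eq:id3}
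\end{align}
We set
\[
Z(B)=1^B(B),\qquad \kappa(B)=Z(B)^{-2}.
\]
By \eqref{eq:id3}, $Z'=-2R(B,-B)Z$, and $Z(0)=1$. Thus $\kappa$ is smooth on $[0,\infty)$ and bounded between positive constants, and $\kappa'$ decays exponentially.

\subsection{Extensions of step functions}
A function of $(B,\xi)$ is \emph{$\kappa$-harmonic} if ${\rm div}(\kappa\nabla P)=0$. Its \emph{conjugate} $P^*$ is defined up to a constant by
\[
\partial_BP^*=\pi\kappa\,\partial_\xi P,\qquad \partial_\xi P^*=-\pi\kappa\,\partial_BP .
\]
These notions are conformally invariant, and we use them in the unit disk with the coordinate
\[
\zeta=e^{\al(-B+\ii\xi)} .
\]
In this coordinate $\nabla\log\kappa\in L^r$ for some $r>2$. Hence $\kappa$-harmonic functions are $C^1$, and they are smooth away from $\zeta=0$. Bounded ones obey the maximum principle, even when finitely many boundary points are ignored.

Let $S(B,\xi)$ be the bounded $\kappa$-harmonic function in the disk with boundary values $\frac12$ for $0<\xi<\gamma$ and $-\frac12$ for $\gamma<\xi<2\gamma$. Let $Y$ be its conjugate vanishing at $\zeta=0$. Both change sign under $\xi\to\xi+\gamma$. Under $\xi\to\gamma-\xi$, the function $S$ is even and $Y$ is odd. For $\ell>0$, let $W_\ell(B,\xi)$ be the bounded $\kappa$-harmonic function on $B>0$ that is odd and $2\ell$-periodic in $\xi$ and has boundary values $\frac12-\frac\xi{2\ell}$ on $(0,2\ell)$. Thus $S(B,\xi)=W_\gamma(B,\xi)-W_\gamma(B,\xi+\gamma)$.

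To compute these functions, let $e$ be holomorphic in a horizontal strip, with $e(-\bar x)=-\overline{e(x)}$, and put
\[
e_w(x)=e(x+\ii w),\qquad I_w=e_w^B(B),\qquad J_w=(e_w')^B(B).
\]
Then $e_w^B(-B)=-\bar I_w$, $(e'_w)^B(-B)=\bar J_w$ and $\partial_wI_w=\ii J_w$. By \eqref{eq:id1} and \eqref{eq:id3},
\begin{equation}
\langle e_w',1^B\rangle=2Z\Re I_w,\qquad \partial_B(Z\Re I_w)=Z\Re J_w,\qquad \partial_B\frac{\Im I_w}Z=\frac{\Im J_w}Z .
\label{eq:IJ}
\end{equation}
It follows that $\langle e'_w,1^B\rangle$ is $\kappa$-harmonic in $(B,w)$, with conjugate $-2\pi\Im I_w/Z$. In particular $\langle n(\cdot,w),1^B\rangle$ is $\kappa$-harmonic whenever $n(x,w)$ is harmonic and even in $x$. From now on we take $e=\Theta_{\gamma/2}$.

\begin{prop}
For $|w|<\gamma/2$,
\begin{equation}
S(B,\tfrac\gamma2+w)=\tfrac12-\langle e'_w,1^B\rangle,\qquad Y(B,\tfrac\gamma2+w)=2\pi\Im I_w/Z .
\label{eq:SY}
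\end{equation}
For $0<\xi<2\ell$,
\begin{equation}
\begin{split}
W_\ell(B,\xi)&=\frac12-\frac{\xi}{2\ell}-\frac12\langle n_\ell(\cdot,\xi),1^B\rangle,\\
n_\ell(x,\xi)&=\frac1{2\pi}\int_{\mathbb R}\big(1+\widehat K(\omega)\big)\frac{\sinh((\ell-\xi)\omega)}{\sinh(\ell\omega)}\,e^{\ii\omega x}\,d\omega .
\end{split}
\label{eq:W}
\end{equation}
\end{prop}

\begin{proof}
The even part of $e'_w$ is $\frac12(K_{\gamma/2-w}+K_{\gamma/2+w})$. It is bounded in $L^1$ and tends to $\frac12(\delta_0+K)$ as $w\to\pm\gamma/2$. Now $\langle\delta_0+K,1^B\rangle=1$ by the definition of $1^B$. The proposed formula for $S$ is therefore bounded and $\kappa$-harmonic in a half-strip, vanishes on its two sides, and equals $\frac12$ at $B=0$. This identifies it with $S$. The formula for $Y$ is its conjugate and vanishes at $w=0$. The same argument gives \eqref{eq:W}, since $n_\ell$ is the harmonic function in $0<\xi<\ell$ with boundary values $\delta_0+K$ and $0$, extended by odd reflection.
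\end{proof}

The arctic curves will involve the normal derivatives
\[
N_\ell(\xi)=-\pi\,\partial_BW_\ell(0,\xi),\qquad M(\xi)=-\pi\,\partial_BS(0,\xi)=N_\gamma(\xi)-N_\gamma(\xi+\gamma).
\]
By \eqref{eq:W}, $N_\ell(\xi)=\pi n_\ell(0,\xi)$ on $(0,2\ell)$. Comparing boundary values shows that $\pi n_\gamma(x,\xi)$ is the real part of $\al\cot(\al(\xi+\ii x))+\cot(\gamma-\xi-\ii x)$. Hence, for $0<|\xi|<\gamma$,
\begin{equation}
N_\gamma(\xi+\gamma)=\al\cot(\al\xi)-\cot\xi,\qquad M(\xi)=\frac{\sin2\eta}{\sin\xi\,\sin(2\eta+|\xi|)} .
\label{eq:NM}
\end{equation}

\section{Critical points of $\kappa$-harmonic functions}
\label{sec:crit}

\subsection{A Cauchy integral for the gradient}
Let $U$ be a Lipschitz Jordan subdomain of the $\zeta$-disk, and let $z$ map it conformally onto the unit disk. Since $d\zeta/dz$ belongs to some $L^{r'}$ with $r'>2$, H\"older's inequality shows that $\nabla_z\log\kappa\in L^r$ for some $r>2$. In this section, $P$ is a bounded $\kappa$-harmonic function on $U$. Its boundary function $b$ is assumed non-constant and of bounded variation, with finitely many jumps. The next lemma is a form of the similarity principle \cite{Vek}.

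\begin{lemma}
\label{lem:cauchy}
There is a continuous function $\varphi$ on $|z|\le1$, real on $|z|=1$, such that
\begin{equation}
\partial_zP=\frac{e^{\varphi(z)}}{2\pi\ii}\int_{|\tau|=1}\frac{d\nu(\tau)}{\tau-z},\qquad d\nu=e^{-\varphi}\,db,\qquad \int d\nu=0 .
\label{eq:cauchy}
\end{equation}
It belongs to a family, depending only on $U$ and $\kappa$, that is compact in the uniform norm.
\end{lemma}

\begin{proof}
Suppose first that $b$ is smooth, so that $P\in W^{2,r}$. The equation gives $\partial_{\bar z}\partial_zP=F\,\partial_zP$ with $|F|\le|\nabla\log\kappa|$. Solve $\partial_{\bar z}\varphi=F$ by a Cauchy transform, and subtract a holomorphic function to make $\varphi$ real on the circle. A H\"older norm of $\varphi$ is then bounded by $C\|F\|_r$. The function $ze^{-\varphi}\partial_zP$ is holomorphic and vanishes at $0$. Its imaginary part on the circle is $-\frac12e^{-\varphi}b'$. The Schwarz formula gives \eqref{eq:cauchy}. In general, mollify $b$ and pass to a subsequence along which $\varphi$ converges uniformly.
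\end{proof}

\subsection{Counting critical points}
We say that $b$ has \emph{type $2N$} if there are \emph{cut points} $\tau_1,\dots,\tau_{2N}$ on the circle such that $db\ge0$ on the open arc $(\tau_1,\tau_2)$, $db\le0$ on $(\tau_2,\tau_3)$, and so on alternately. Jumps at the cut points may have either sign. Part (a) below is in the tradition of the Rad\'o--Kneser--Choquet theorem and of \cite{Ale}.

\begin{lemma}
\label{lem:crit}
\begin{enumerate}
\item[(a)] If $b$ has type $2$, then $P$ has no critical point, and $\partial_zP$ does not vanish to second order at any boundary point near which $b$ is constant. If $b$ has type $4$, then $P$ has at most one critical point, and it is a simple zero of $\partial_zP$.
\item[(b)] Let $b_n$ have type $4$, with fixed cut points and bounded total variation, and suppose that the critical points $z_n$ tend to a point $\tau_*$ of the circle. Then neither of the following holds for all $n$ with a fixed $\delta>0$:
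\begin{itemize}
\item $|db_n|\ge\delta|d\tau|$ on a fixed neighborhood of $\tau_*$;
\item $\tau_*$ is not a cut point, and $b_n$ has a jump of size at least $\delta$ there.
\end{itemize}
\item[(c)] If $b$ has type $4$ and $|db|\ge\delta|d\tau|$ everywhere, then $P$ has a critical point.
\item[(d)] Let $b$ have type $4$ and be continuous at $\tau_1$ and $\tau_3$. If $P$ has a critical point, the critical value is $\inf_\Gamma\sup_\Gamma P$, where $\Gamma$ runs over the paths in $U$ from $\tau_1$ to $\tau_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the integral in \eqref{eq:cauchy} has zeros $z_1,\dots,z_N$. Then $\nu$ annihilates $1$, the functions $(\tau-z_j)^{-1}$ (with higher powers for multiple zeros), and their complex conjugates. By counting dimensions,
\begin{equation}
\int\frac{T(\tau)\,d\nu(\tau)}{\prod_j|\tau-z_j|^2}=0
\label{eq:orth}
\end{equation}
for all trigonometric polynomials $T$ of degree at most $N$. If $b$ has type $2N$, choose $T$ vanishing only at the cut points, with $T\,d\nu\ge0$. Then $\nu$ is supported on the cut points, and interpolation at these points gives $\nu=0$, a contradiction. A double zero $z_1$ on the circle, outside the support of $\nu$, likewise gives \eqref{eq:orth} with $N=1$.

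(b) Use \eqref{eq:orth} with $N=1$. Take $T=\Im(\tau/\tau_*)$ if $\tau_*$ is a cut point, and $T=1$ otherwise. Near $\tau_*$ the measure $T\,d\nu_n$ has a constant sign, and under either hypothesis its contribution diverges. The rest of the circle gives a bounded contribution.

(c) The two arguments above apply to the Cauchy integral of any measure of total mass zero with the stated signs. After a M\"obius transformation we may assume $\tau_3=-\tau_1$ and $\tau_4=-\tau_2$. Choose a measure $\nu_0$ of total mass zero, invariant under $\tau\to-\tau$, whose density on each arc is a nonzero constant with the sign of $\nu$. Its Cauchy integral vanishes at $0$. By (b), the zeros for $(1-t)\nu_0+t\nu$, $0\le t\le1$, stay in a compact set. Their number is therefore constant.

(d) Let $z_0$ be the critical point. By (a), $P-P(z_0)=\Re\big(C(z-z_0)^2\big)+o(|z-z_0|^2)$ with $C\neq0$. The two descending directions lie in different components of $\{P<P(z_0)\}$. Otherwise a closed curve on which $P\le P(z_0)$ would enclose an ascending direction. By the maximum principle, each of the two components reaches a point of continuity of $b$ where $b<P(z_0)$. By monotonicity it then extends along the boundary to a neighborhood of $\tau_1$ or $\tau_3$. So one component reaches $\tau_1$ and the other $\tau_3$, which proves the claim.
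\end{proof}

\subsection{The slope map}
For $j\in\{v,d,h\}$ put $S_j=S(B,\xi+\theta_j)$ and $Y_j=Y(B,\xi+\theta_j)$, and define
\[
\bs(\zeta)=(S_v+S_d,\ S_h+S_d).
\]
On the circle, $\bs$ is constant between the six \emph{jump points} $\xi=-\theta_j$, $\gamma-\theta_j$. It equals
\begin{equation}
(0,1)\ \text{ on }(-u_3,0),\qquad (1,1)\ \text{ on }(0,\gamma-u_1),\qquad (1,0)\ \text{ on }(\gamma-u_1,\gamma-u_3),
\label{eq:arcs}
\end{equation}
and takes the opposite values on the opposite arcs. It thus visits the vertices of $\cN$ in cyclic order.

\begin{lemma}
\label{lem:diffeo}
The map $\bs$ is a $C^1$ diffeomorphism from the open disk onto the interior of $\cN$.
\end{lemma}

\begin{proof}
Every nonzero linear form in $\bs$ has boundary values of type $2$. By Lemma~\ref{lem:crit}(a), the differential of $\bs$ is invertible. By the maximum principle, $\bs$ takes values in the interior of $\cN$, and it approaches $\partial\cN$ as $|\zeta|\to1$. A proper local diffeomorphism from a disk to a simply connected domain is a diffeomorphism.
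\end{proof}

\section{The surface tension}
\label{sec:tension}

The surface tension $\sigma$ is defined in Appendix~\ref{app:var}, where it is shown to be convex and continuous on $\cN$. Since $e^{-\sigma(1,1)}$ is the weight of the empty node, the following result determines it.

\begin{thm}
\label{thm:sigma}
The surface tension of the 20V model is $C^2$ in the interior of $\cN$, and
\begin{equation}
\nabla\sigma(\bs(\zeta))=\big(Y_h+Y_d,\ -Y_v-Y_d\big).
\label{eq:grad}
\end{equation}
Its Hessian is positive definite, with determinant $\pi^2\kappa(B)^2$.
\end{thm}

It is enough to show that the right side of \eqref{eq:grad} is a subgradient of $\sigma$ for a dense set of $\zeta$. By continuity it is then a subgradient everywhere, and a convex function with a continuous choice of subgradient is $C^1$. The other statements follow from Lemma~\ref{lem:diffeo} and the conjugacy of $S$ and $Y$.

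\subsection{A strip of triangular lattice in a 6V model}
\label{sec:strip}
Fix $B$ and a generic $\xi$, and shift the three rapidities to
\[
w_j=\theta_j+\xi-\gamma/2 .
\]
This does not change the weights. We first reduce to the case
\begin{equation}
-\gamma/2<w_v<w_d<w_h<\gamma/2,\qquad w_d>0 .
\label{eq:sector}
\end{equation}
Reversing the reference orientation of a family of lines exchanges $a$ and $b$ in \eqref{eq:abc}. It amounts to shifting $w_j$ by $\pm\gamma$, and it changes the signs of $S_j$ and $Y_j$. A rotation of the triangular lattice by $60^\circ$ therefore acts as $(w_v,w_d,w_h)\to(w_d,w_h,w_v+\gamma)$, and it preserves the form of \eqref{eq:grad}. Rotations bring all three rapidities into $(-\gamma/2,\gamma/2)$ modulo $2\gamma$. The reflection $x\leftrightarrow y$ acts as $(w_v,w_d,w_h)\to(-w_h,-w_d,-w_v)$. It also preserves \eqref{eq:grad}, since $S$ is even and $Y$ is odd in $w$. This gives \eqref{eq:sector}.

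Now consider a 6V model on a vertical cylinder whose rows have the alternating rapidities $w_d,w_h$. It has $N$ columns of rapidity $0$, followed by $N_1$ pairs of columns of rapidities $w_v,w_d$. Where a row and a column of rapidity $w_d$ meet, we have $b=0$ and $a=c=\sin\gamma$. Such a vertex simply connects West to South and North to East, so these lines join up into diagonals. The $N_1$ pairs of columns thus form a strip of the 20V model, with an extra factor $\sin\gamma$ per node, which we divide out. The other $N$ columns form a strip of what we call the \emph{auxiliary lattice}. Let $\sigma_0$ be its surface tension, a unit cell being one column by two rows.

Fix the number $m$ of occupied edges between two consecutive rows. Weight each configuration by $e^{N\beta\,\delta h}$, where $\delta h$ is the height increment along a fixed vertical seam. Let $\Lambda$ be the spectral radius of the transfer matrix of a pair of rows. We let $N\to\infty$ with $N_1/N\to\epsilon$ and $m/N\to\rho$. The height increment around the cylinder is then asymptotic to $N\bar p$, where
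\[
\bar p=\tfrac12+\epsilon-\rho .
\]
For $|\bar p|<\frac12$ we claim that
\begin{equation}
f(\bar p,\beta,\epsilon):=\lim\frac{\log\Lambda}N=\max\big\{\beta q-\sigma_0(p',q)-\epsilon\,\sigma(p,q)\ :\ p'+\epsilon p=\bar p\big\}.
\label{eq:strip}
\end{equation}
Indeed, $\Lambda^{N}$ is at least any diagonal entry of the $N$-th power of the matrix. Proposition~\ref{prop:var}(ii), applied to an affine profile of interior slope in each strip, gives the lower bound. Conversely, $\Lambda^{rN}$ is at most the sum of all entries of the $rN$-th power. For any profile on a cylinder of height $rN$, the mean horizontal slopes of the two strips satisfy the constraint in \eqref{eq:strip}. Their mean vertical slopes differ from the slope along the seam by $O(1/r)$. Proposition~\ref{prop:var}(i) and Jensen's inequality give the upper bound as $r\to\infty$.

\subsection{The free energy from the Bethe Ansatz}
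Let $\varrho=(e_0')^B$ and $\rho_0=\langle\varrho,1\rangle$. Proposition~\ref{prop:bethe} shows that, for $(\rho,\beta,\epsilon)$ near $(\rho_0,0,0)$, $f$ is the smooth function
\begin{equation}
\begin{split}
f=\beta-\epsilon\log\sin\gamma+\Re\sum_{w}\Big[&\log\sin(\gamma-w)+\epsilon\sum_{w'}\log\sin(\gamma-w+w')\\
&-2\pi\ii\int e_w(x(t))\,dt\Big].
\end{split}
\label{eq:f}
\end{equation}
Here and below, $w\in\{w_d,w_h\}$, $w'\in\{w_v,w_d\}$ and $|t|\le\rho/2$. The function $x(t)$ solves
\begin{equation}
e_0(x(t))+\epsilon\sum_{w'}e_{w'}(x(t))+\frac{\ii\beta}{2\pi}-\int\Theta_\gamma\big(x(t)-x(t')\big)\,dt'=t .
\label{eq:bethe}
\end{equation}
At $(\rho_0,0,0)$ it is real and covers $[-B,B]$, with $dt=\varrho(x)\,dx$.

We only need the first derivatives of $f$ at this point. If a small function $\phi(x(t))$ is added to the left side of \eqref{eq:bethe}, then $\varrho\,\delta x=-\phi^B$. The last term of the bracket in \eqref{eq:f} then changes by $2\pi\ii\langle e'_w,\phi^B\rangle$. With \eqref{eq:SY}, this gives
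\[
\partial_\beta f=S_d+S_h=:q .
\]
At $\beta=\epsilon=0$, varying $\rho$ amounts to varying $B$. By \eqref{eq:id2}, $\partial_B\langle e_w,\varrho\rangle=2\ii\varrho(B)\Im I_w$ and $\partial_B\rho_0=2\varrho(B)Z$. Hence
\[
-\partial_{\bar p}f=\partial_\rho f=Y_d+Y_h=:\chi .
\]
Finally, at fixed $\bar p$ we have $d\rho=d\epsilon$, so that
\begin{equation}
\partial_\epsilon f=\sum_{w,w'}G_{w,w'}-\log\sin\gamma,\qquad
G_{w,w'}=\log\sin(\gamma-w+w')+\frac{\pi\Im I_w}{Z}+2\pi\ii\langle e'_w,e_{w'}^B\rangle .
\label{eq:deps}
\end{equation}

\subsection{Identification of the gradient}
Consider the partial Legendre transform
\[
G(\chi,q)=\max_p\,\big[\chi p-\sigma(p,q)\big],
\]
which is concave in $q$. We claim that, at the point considered above,
\begin{equation}
\partial_\epsilon f=G(\chi,q).
\label{eq:G}
\end{equation}
Write $f_0(\bar p)=f(\bar p,0,0)$, a concave function with derivative $-\chi$. Since $f$ is differentiable in $\beta$, the value $q$ is the only minimizer of $\sigma_0(\bar p,\cdot)$. If $(p_\epsilon,q_\epsilon)$ is optimal in \eqref{eq:strip} at $\beta=0$, then $q_\epsilon\to q$, and
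\[
f(\bar p,0,\epsilon)\le f_0(\bar p-\epsilon p_\epsilon)-\epsilon\sigma(p_\epsilon,q_\epsilon)\le f_0(\bar p)+\epsilon\big[\chi p_\epsilon-\sigma(p_\epsilon,q_\epsilon)\big].
\]
Conversely, take $p$ with $(p,q)$ in the interior of $\cN$, and let $q'_\epsilon$ minimize $\sigma_0(\bar p-\epsilon p,\cdot)$. Then $q'_\epsilon\to q$ and $f(\bar p,0,\epsilon)\ge f_0(\bar p-\epsilon p)-\epsilon\sigma(p,q'_\epsilon)$. These two inequalities prove \eqref{eq:G}.

The auxiliary lattice depends on $\xi$, but the function $G$ does not. We may therefore differentiate \eqref{eq:deps} and \eqref{eq:G} in both $B$ and $\xi$. Since $\partial_\xi=\partial_w+\partial_{w'}$, the identities \eqref{eq:id2}, \eqref{eq:id1} and \eqref{eq:IJ} give
\[
\partial_BG_{w,w'}=\frac\pi Z\Im J_w-4\pi\Im(J_wI_{w'}),\qquad
\partial_\xi G_{w,w'}=\frac\pi Z\Re J_w-4\pi\Re(J_wI_{w'}).
\]
Denote the two functions in \eqref{eq:SY} by $S_w=\frac12-2Z\Re I_w$ and $Y_w$. By \eqref{eq:IJ},
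\[
dS_w=2Z(-\Re J_w\,dB+\Im J_w\,d\xi),\qquad dY_w=\frac{2\pi}Z(\Im J_w\,dB+\Re J_w\,d\xi).
\]
Comparing, we find $dG_{w,w'}=S_{w'}\,dY_w+Y_{w'}\,dS_w$. Summing over $w$ and $w'$ gives
\[
dG=(S_v+S_d)\,d\chi+(Y_v+Y_d)\,dq .
\]
The pair $(\chi,q)$ is a local coordinate, because $\chi$ is conjugate to $q$ and $q$ has no critical point. So $G$ is differentiable at $(\chi,q)$, and the maximum defining it is attained at $p=S_v+S_d$. By concavity in $q$, for all $(\tilde p,\tilde q)\in\cN$,
\[
\chi\tilde p-\sigma(\tilde p,\tilde q)\le G(\chi,\tilde q)\le\chi p-\sigma(p,q)+(Y_v+Y_d)(\tilde q-q).
\]
This says that $(\chi,-Y_v-Y_d)$ is a subgradient of $\sigma$ at $\bs(\zeta)$, and completes the proof of Theorem~\ref{thm:sigma}.

\section{The limit shape of a rectangle}
\label{sec:rect}

Let $D=[0,A]\times[0,A']$. Fix boundary heights on $nD$ that admit at least one configuration. Suppose that, after rescaling, they converge uniformly to a function $g$ that is affine on each side.

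The graph of $g$ over the left and bottom sides spans a plane, of slope $s_0=(p_0,q_0)$. Its graph over the top and right sides spans a plane of slope $s_1=(p_1,q_1)$. Both slopes lie in $\cN$, as one sees by comparing the ends of short diagonals near $(0,0)$ and $(A,A')$. The two planes agree at $(A,0)$ and $(0,A')$, so $s_1-s_0$ is a multiple of $(A',A)$. We leave aside the flat case $s_0=s_1$, whose limit shape is the plane. Reversing all arrows if necessary, we assume that the multiple is positive. Then $g$ is the maximum of the two planes. Put
\[
\mathcal R=[p_0,p_1]\times[q_0,q_1],\qquad \Pi=\mathcal R\cap\cN,\qquad U=\bs^{-1}({\rm int}\,\Pi).
\]

\begin{thm}
\label{thm:main}
There is a unique continuous function $c$ on $\Pi$ such that $c\circ\bs$ is $\kappa$-harmonic in $U$ and
\begin{equation}
c(p,q)=\max\big\{g(A,0)-pA,\ g(0,A')-qA'\big\}\qquad\text{on }\partial\Pi .
\label{eq:cbdry}
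\end{equation}
The 20V model on $nD$ has the limit shape
\begin{equation}
h(X)=\inf_\Gamma\ \max_{s\in\Gamma}\ \big[\,s\cdot X+c(s)\,\big],
\label{eq:minimax}
\end{equation}
where $\Gamma$ runs over the paths in $\Pi$ from $s_0$ to $s_1$.
\end{thm}

We write $P=s\cdot X+c(s)$, and regard it as a function of $s$ or of $\zeta$ according to need. By Proposition~\ref{prop:var}, it suffices to construct $c$ and to show that every minimizer of $\int_D\sigma(\nabla\,\cdot)$ with boundary values $g$ equals $h$.

\subsection{The family of tangent planes}
\label{sec:planes}
The right side of \eqref{eq:cbdry} is convex, and it is affine on each side of the polygon $\Pi$. For each side it therefore has an affine minorant and an affine majorant on $\Pi$ that agree with it on that side. Affine functions of $\bs$ are $\kappa$-harmonic, so these serve as barriers. Solving the Dirichlet problem on smaller polygons that exhaust $\Pi$ then produces $c$. Uniqueness is the maximum principle.

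The points $s_0$ and $s_1$ split $\partial\Pi$ into two paths. Along the upper one,
\[
P=g(A,0)-p\,(A-x)+q\,y .
\]
This path first follows $p=p_0$, where $P$ increases. It may then follow a piece of the edge $q-p=1$ of $\cN$, which corresponds to a single jump point in the $\zeta$-disk. It ends along $q=q_1$, where $P$ decreases. The lower path is symmetric. If $X$ is on the bottom or right side of $D$, then $P$ is monotone along the whole upper path. On the other two sides it is monotone along the lower path. Hence $h=\max(P(s_0),P(s_1))=g$ on $\partial D$. Also, $h$ is Lipschitz by \eqref{eq:minimax}.

Call the data \emph{regular} if no corner of $\mathcal R$ lies in the relative interior of an edge of $\cN$. In that case $U$ is a Lipschitz Jordan domain. Indeed, it is bounded by arcs of the circle and by level curves of $p$ and $q$. Inside the disk these curves are $C^1$ and meet transversally, by Lemma~\ref{lem:diffeo}. The curves $p=0$ and $q=0$ are diameters, by symmetry. The other level curves end at jump points. After rescaling around a jump point, $\bs$ converges, with its derivatives, to an affine function of the polar angle. So curves that end at different points of an edge of $\cN$ arrive with different tangents, transversally to the circle.

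For regular data and $X$ in the interior of $D$, the boundary function of $P$ on $\partial U$ has type $4$, \emph{with cut points that do not depend on $X$}. The points $\tau_1$ and $\tau_3$ correspond to $s_0$ and $s_1$, and $P$ is continuous there. Each of $\tau_2$, $\tau_4$ corresponds to another corner of $\mathcal R$, or to the edge of $\cN$ that cuts this corner off. By uniform continuity of $c$, the infimum in \eqref{eq:minimax} may be taken over paths in $U$ from $\tau_1$ to $\tau_3$.

\subsection{Melting the frozen regions}
\label{sec:melt}
Assume that the data are regular. Choose a $\kappa$-harmonic function $c_0$ on $U$ with $|c_0|\le1$ whose boundary function is continuous, and is linear with nonzero slope on each of the four arcs in the coordinate $z$. Take the same directions of monotonicity as for $P$. For $\delta>0$ put
\[
P_\delta(\zeta;X)=P(\zeta;X)+\delta\,c_0(\zeta).
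\]
By Lemma~\ref{lem:crit}(a) and (c), $P_\delta$ has exactly one critical point $\zeta_\delta(X)$ for \emph{every} $X$ in the interior of $D$. By (b) and uniqueness, it depends continuously on $X$. By (d), the critical value $h_\delta(X)$ satisfies
\begin{equation}
|h_\delta-h|\le\delta .
\label{eq:close}
\end{equation}

Let $h^*_\delta(X)$ be the value at $\zeta_\delta(X)$ of the conjugate function
\[
P_\delta^*=x\,(Y_v+Y_d)+y\,(Y_h+Y_d)+(c\circ\bs+\delta c_0)^* ,
\]
which is critical at the same point. Where $\zeta_\delta\ne0$, the critical point is nondegenerate, hence smooth in $X$, and the chain rule gives
\begin{equation}
\nabla h_\delta=\bs(\zeta_\delta),\qquad \nabla h_\delta^*=(Y_v+Y_d,\ Y_h+Y_d)(\zeta_\delta).
\label{eq:envelope}
\end{equation}
By Lemma~\ref{lem:diffeo}, $\zeta_\delta(X)=0$ for at most one $X$, so \eqref{eq:envelope} holds there too by continuity. Theorem~\ref{thm:sigma} now gives $\nabla\sigma(\nabla h_\delta)=(\partial_yh^*_\delta,-\partial_xh^*_\delta)$. This is a continuous field of zero divergence.

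Let $\tilde h$ be a minimizer with arbitrary boundary values $\tilde g$, and let $C=\sup_{\partial D}|\tilde g-g|+2\delta$. By \eqref{eq:close}, the open set $O=\{\tilde h>h_\delta+C\}$ is compactly contained in the interior of $D$. Comparing $\tilde h$ with $\min(\tilde h,h_\delta+C)$, we get
\[
0\ge\int_O\big[\sigma(\nabla\tilde h)-\sigma(\nabla h_\delta)\big]
=\int_O\big[\sigma(\nabla\tilde h)-\sigma(\nabla h_\delta)-\nabla\sigma(\nabla h_\delta)\cdot(\nabla\tilde h-\nabla h_\delta)\big].
\]
Since $\nabla h_\delta$ is interior to $\cN$, the last integrand is positive unless $\nabla\tilde h=\nabla h_\delta$. Hence $O$ is empty. The opposite inequality is proved in the same way. Letting $\delta\to0$, we obtain
\begin{equation}
\sup_D|\tilde h-h|\le\sup_{\partial D}|\tilde g-g| .
\label{eq:compare}
\end{equation}
With $\tilde g=g$, this proves the theorem for regular data.

\subsection{The remaining boundary conditions}
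Suppose that $s_0$ and $s_1$ lie on the same edge $|p-q|=1$. Then the height increment along every diagonal is extremal, and the only possible profile is the maximum of the two planes. Formula \eqref{eq:minimax} gives this profile, by taking $\Gamma$ along the edge.

In all other cases, move $s_0$ and $s_1$ slightly towards each other, keeping $g(A,0)$ and $g(0,A')$ fixed. The new data are regular, the right side of \eqref{eq:cbdry} is unchanged, and the new polygons increase to $\Pi$ as the displacement tends to zero. By uniform continuity of $c$ and the maximum principle, the new functions $c$ converge uniformly to the original one. So do the functions \eqref{eq:minimax}, as one sees by projecting paths onto the smaller polygons. Applying \eqref{eq:compare} to the new data, with $\tilde g$ the original boundary values, completes the proof of Theorem~\ref{thm:main}.

\section{Domain wall boundary conditions}
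\label{sec:DW}

Take $D=[0,1]^2$. For the three domain wall boundary conditions, the data are regular, $s_1=(1,1)$, and \eqref{eq:cbdry} reads $c=-\min(p,q)$. We omit the argument $B$ in the next formulas.

For DWBC1 and 2 we have $s_0=(-1,-1)$, and $U$ is the whole disk. Matching the jumps and the mean of the boundary values gives
\begin{equation}
P=xS(\xi)+yS(\xi+u_1)+(x+y-1)S(\xi+u_3)-W_\gamma(\xi)+W_\gamma(\xi+u_1+\gamma)+\frac{u_1}{2\gamma}.
\label{eq:P12}
\end{equation}
On the six arcs, $P$ equals the \emph{frozen planes} $y$, $x+y-1$, $x$, $1-y$, $1-x-y$ and $1-x$.

For DWBC3 we have $s_0=(0,0)$ and $\Pi=[0,1]^2$. The domain $U$ is the sector
\[
-\frac{u_3}2<\xi<\ell-\frac{u_3}2,\qquad \ell=\gamma-\frac{u_1}2 .
\]
The function $c$ vanishes on its two radii, and odd reflection gives
\begin{equation}
\begin{split}
P={}&xS(\xi)+yS(\xi+u_1)+(x+y)S(\xi+u_3)\\
&-W_\ell(\xi)-W_\ell(\xi+u_3)+W_\ell(\xi+u_1-\gamma)+W_\ell(\xi+\gamma-u_2).
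\end{split}
\label{eq:P3}
\end{equation}
The sector meets the three arcs \eqref{eq:arcs}, and the frozen planes are $y$, $x+y-1$ and $x$.

\begin{thm}
\label{thm:DW}
For each $\zeta\in U$, the linear equations $\nabla_\zeta P=0$ have a unique solution $X(\zeta)$. The map $\zeta\mapsto X(\zeta)$ is a homeomorphism onto an open subset $\cL$ of $(0,1)^2$, the liquid region. The limit shape satisfies
\[
h(X(\zeta))=P(\zeta;X(\zeta)),\qquad \nabla h(X(\zeta))=\bs(\zeta),
\]
and at each point outside $\cL$ it equals one of the frozen planes. Within the open square, $\partial\cL$ is the closure of the envelope of the following lines, where $\xi$ runs over the circular arcs of $\partial U$. For DWBC1 and 2,
\begin{equation}
(x-1)M(\xi)+yM(\xi+u_1)+(x+y-1)M(\xi+u_3)=N_\gamma(\xi+\gamma)-N_\gamma(\xi+u_1+\gamma),
\label{eq:lines12}
\end{equation}
and the envelope is the curve predicted in \cite[Theorem 5.1]{DDG}. For DWBC3,
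\begin{equation}
\begin{split}
xM(\xi)&+yM(\xi+u_1)+(x+y)M(\xi+u_3)\\
&=N_\ell(\xi)+N_\ell(\xi+u_3)-N_\ell(\xi+u_1-\gamma)-N_\ell(\xi+\gamma-u_2).
\end{split}
\label{eq:lines3}
\end{equation}
\end{thm}

\subsection{The liquid and frozen regions}
We start with an observation on DWBC3. On the two radii, $P$ equals $yq$ and $xp$. By Lemma~\ref{lem:diffeo}, these have nonzero derivatives in $|\zeta|$ for $0\le|\zeta|<1$, provided $x,y>0$. The opening of the sector is less than $\pi$, so $|d\zeta/dz|$ is bounded below near its vertex. The first condition of Lemma~\ref{lem:crit}(b) therefore holds at every point of $\partial U$ with $|\zeta|<1$.

Let $X$ be a point of the open square for which $P$ has no critical point. Perturb $P$ as in Section~\ref{sec:melt}, but now place $\tau_2$ and $\tau_4$ inside arcs on which $P$ is constant and locally maximal. As $\delta\to0$, a subsequence of the critical points tends to a point $\tau_*$, which must lie on $\partial U$. By Lemma~\ref{lem:crit}(b), $\tau_*$ is on the circle $|\zeta|=1$ and $P$ has no jump there. By Lemma~\ref{lem:crit}(d), $h(X)=P(\tau_*;X)$, which is the value of a frozen plane.

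By Lemma~\ref{lem:diffeo}, $X(\zeta)$ is well defined and continuous. It never lies on $\partial D$, because there the boundary function of $P$ has type $2$ (Section~\ref{sec:planes}). It does take some value in the open square. For DWBC1 and 2, the function $P(\,\cdot\,;\frac12,\frac12)$ is even in $\zeta$, so $X(0)=(\frac12,\frac12)$. For DWBC3, take $X=(\epsilon,\epsilon)$ with $\epsilon$ small, and the path $p=q$ in \eqref{eq:minimax}. Since $c<0$ on this path except at its origin, we get $0\le h(X)\le\epsilon/2$. This is not the value of a frozen plane, so $P$ has a critical point.

By connectedness, $X(U)$ lies in the open square. The map is injective by Lemma~\ref{lem:crit}(a), hence a homeomorphism onto an open set. The formula for $h$ is Lemma~\ref{lem:crit}(d), and the formula for $\nabla h$ follows as in \eqref{eq:envelope}.

\subsection{The arctic curve}
The boundary of $\cL$ is the set of limit points of $X(\zeta)$ as $\zeta\to\partial U$.

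Near a point $(0,\xi)$ of an open circular arc, $P$ is smooth up to the boundary and constant along it. Put $Q(\xi;X)=\partial_BP(0,\xi;X)$. The system $\partial_BP=B^{-1}\partial_\xi P=0$ tends to $Q=\partial_\xi Q=0$. The limiting system is nondegenerate, by Lemma~\ref{lem:crit}(a) applied to linear forms in $\bs$. So $X(\zeta)$ tends to the corresponding point of the envelope of the lines $Q=0$. These are the lines \eqref{eq:lines12} and \eqref{eq:lines3}.

We now examine the other points of $\partial U$, looking for limit points $X$ in the open square. Lemma~\ref{lem:crit}(b) excludes the jump points where the jump of $P$ has size $x$, $y$, $1-x$ or $1-y$. For DWBC3 it also excludes the points with $|\zeta|<1$. At the corner $(0,-u_3/2)$ of the sector, \eqref{eq:P3} is smooth and $Q=y\,\partial_Bq\ne0$ by Hopf's lemma. The other corner is symmetric.

There remain, for DWBC1 and 2, the two points $\tau_*$ where the jump is $\pm(x+y-1)$. Suppose that $\zeta_n\to\tau_*$ and $X(\zeta_n)\to X$. Along a subsequence this jump has a constant sign, so we can choose fixed cut points different from $\tau_*$. Lemma~\ref{lem:crit}(b) then gives $x+y=1$, and $P(\,\cdot\,;X)$ is smooth near $\tau_*$. Next, pass to the limit in \eqref{eq:orth} with $T=\Im(\tau/\tau_*)$, using the compactness in Lemma~\ref{lem:cauchy}. Together with $\int d\nu=0$, this shows that the integral \eqref{eq:cauchy} for $P(\,\cdot\,;X)$ vanishes at $\tau_*$. Thus $Q=0$ there. This is an affine condition on the line $x+y=1$, and by Hopf's lemma it fails at $X=(1,0)$. It therefore determines a single point, which is the common endpoint of the two adjacent portions of the envelope.

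Finally, substitute \eqref{eq:NM} in \eqref{eq:lines12} for $-u_3<\xi<\gamma-u_1$. The line becomes
\begin{multline*}
y+\frac{M(\xi)+M(\xi+u_3)}{M(\xi+u_1)+M(\xi+u_3)}\,(x-1)\\
=\frac{\cot(\xi+u_1)-\cot\xi+\al\cot(\al\xi)-\al\cot(\al(\xi+u_1))}{M(\xi+u_1)+M(\xi+u_3)} .
\end{multline*}
For $\xi>0$ this is the tangent to the ``normal'' portion of \cite{DDG}. For $\xi<0$ it is the tangent to the ``shear'' portion, because
\[
\sin(\xi+u_3)\sin(\xi+u_3+2\eta)+\sin\xi\,\sin(2\eta-\xi)=\sin(2\xi+u_3)\sin(u_3+2\eta).
\]
The other four portions follow from the symmetries $(x,y,\mu)\to(y,x,-\mu)$ and $(x,y)\to(1-x,1-y)$. This completes the proof of Theorem~\ref{thm:DW}.

\subsection{DWBC3 with uniform weights}

\begin{thm}
\label{thm:cycloid}
For the uniform 20V model with DWBC3, the boundary between the liquid region and the empty phase is the arc of cycloid
\begin{equation}
y-x=\frac{\vartheta+\sin\vartheta}\pi,\qquad x+y=\frac32-\frac{1-\cos\vartheta}\pi,\qquad |\vartheta|\le\frac\pi2 .
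\label{eq:cycloid}
\end{equation}
It touches the right side at $(1,\frac12-\frac1\pi)$. A second portion of the arctic curve joins this point to $(\frac54-\frac1\pi,0)$. It is the image of the arc $-\pi\le\vartheta\le-\frac\pi2$ of the same cycloid under $(x,y)\mapsto(x,1-x+y)$. The third portion is the mirror image of the second in the line $x=y$.
\end{thm}

\begin{proof}
Here $\gamma=\frac{3\pi}4$, $u_1=\ell=\frac\pi2$, $u_2=u_3=\frac\pi4$, and $\widehat K(\omega)=-1/(2\cosh\frac{\pi\omega}4)$. For $0<\xi<\frac\pi2$, \eqref{eq:W} gives
\[
N_\ell(\xi)-N_\ell(\xi+\tfrac\pi2)=\frac12\int_{\mathbb R}\big(1+\widehat K(\omega)\big)\frac{\cosh((\frac\pi4-\xi)\omega)}{\cosh\frac{\pi\omega}4}\,d\omega=\frac2{\sin2\xi}-\frac{1-4\xi/\pi}{\cos2\xi}.
\]
The left side changes sign under $\xi\to\xi+\frac\pi2$. The right side of \eqref{eq:lines3} is the sum of its values at $\xi$ and $\xi+\frac\pi4$. Put $t=2\xi$. For $0<t<\frac\pi2$, \eqref{eq:NM} shows that the coefficients of $x$ and $y$ in \eqref{eq:lines3} are $2/\sin t$ and $2/\cos t$. The lines are therefore
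\[
x\cos t+y\sin t=\Big(1-\frac t\pi\Big)\cos t+\Big(\frac12+\frac t\pi\Big)\sin t .
\]
Their envelope is \eqref{eq:cycloid}, with $\vartheta=2t-\frac\pi2$. For $-\frac\pi4<t<0$, the same substitution gives the same equation with $y$ replaced by $x+y-1$. The last portion follows by symmetry.
\end{proof}

A single portion was anticipated for DWBC3 in \cite[Section 8.3]{DDG}. There are in fact three, but for uniform weights the two extra frozen regions are small, since $\frac54-\frac1\pi\approx0.93$.

\begin{remark}
Here is an independent heuristic check, which is not used in the proofs. The tangents to \eqref{eq:cycloid} meet the side $x=1$ at height $r(t)=\frac12+\frac t\pi-\frac t\pi\cot t$. Let $Z_n=1,3,29,901,\dots$ count the DWBC3 configurations. Read backwards, the tangent method predicts
\[
\lim_{n\to\infty}\frac1n\log\frac{Z_n}{Z_{n-1}}=\int_0^{\pi/2}\frac{1-r(t)}{\cos t}\,dt=\frac{4\,\mathsf G}\pi,
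\]
where $\mathsf G$ is Catalan's constant. The enumeration conjectured in \cite{DFG} makes $2^nZ_n^2$ the number of domino tilings of a $2n\times2n$ square. Kasteleyn's asymptotics \cite{Kas} then give the same constant.
\end{remark}

\section{Discussion/Conclusion}
\label{sec:conclusion}

Theorem~\ref{thm:DW} gives a new meaning to the lines of the tangent method: they express the vanishing of the normal derivative of the family of tangent planes. The exponent $\al=\pi/\gamma$ came in \cite{DDG} from the asymptotics of a determinant. Here it reflects the period $2\gamma$ of the variable $\xi$. For DWBC3 the relevant period is $2\ell$. This is how a non-algebraic curve arises for uniform weights, although the DWBC1 and 2 curves are then piecewise algebraic.

Our results are macroscopic. The arctic curve is understood as the boundary of the liquid region of the limit shape, and we have not excluded $o(n)$ paths straying into a frozen region. The density of diagonal steps plotted in \cite{DDG} should be $\frac12-S_d$ at the point $X(\zeta)$. It is not determined by the macroscopic height, and we have not proved this. We have not treated the antiferroelectric regime either. Finally, Theorem~\ref{thm:sigma} applies to any domain, but for polygons with more than four sides we expect the Dirichlet problem to contain unknown parameters, as it does for dimers \cite{KO}.

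\appendix

\section{The variational principle}
\label{app:var}

This material is standard \cite{CKP,LT}. We include a proof because our weights need not satisfy any monotonicity condition.

The lattice is the triangular one or the auxiliary one. In the second case $\cN$ stands for $[-\frac12,\frac12]\times[-1,1]$. Both lattices are periodic arrangements of lines with positive node weights. A partial height function with the right parities extends if and only if its increment between any two faces is at most half the number of lines separating them. Up to $O(1)$, this bound is the support function of $\cN$.

A \emph{profile} is a Lipschitz function with gradient in $\cN$. Let $\mathcal Z_L(s,\delta)$ be the total weight of the configurations in an $L\times L$ box whose height function stays within $\delta L$ of a plane of slope $s$. Define
\[
\sigma(s)=-\lim_{\delta\to0}\limsup_{L\to\infty}L^{-2}\log\mathcal Z_L(s,\delta).
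\]

\begin{prop}
\label{prop:var}
The function $\sigma$ is convex and continuous on $\cN$. Let $h$ be a profile on a convex polygon $D$, and put $\mathcal E=\int_D\sigma(\nabla h)$.
\begin{enumerate}
\item[(i)] For each $\epsilon>0$ there is $\delta>0$ such that, for large $n$, the configurations on $nD$ whose rescaled height is within $\delta$ of $h$ have total weight at most $e^{-n^2(\mathcal E-\epsilon)}$.
\item[(ii)] Fix extendable boundary heights that converge uniformly, after rescaling, to those of $h$. If the lattice is triangular, or if $h$ is affine with slope interior to $\cN$, the partition function is at least $e^{-n^2(\mathcal E+o(1))}$.
\end{enumerate}
Hence, for the 20V model, a unique minimizer with the given boundary values is the limit shape.
\end{prop}

\begin{proof}
\emph{Gluing.} Let $s$ be interior and $\epsilon>0$. Take a large box with extendable boundary heights within $\delta L$ of a plane of slope $s$. Fill it, except for a thin collar, with boxes of a fixed size that nearly realize the $\limsup$, separated by thin corridors. Since $s$ is interior, the extension criterion holds once $\delta$ and the tolerance in the small boxes are small enough. So arbitrary choices of configurations in the small boxes can be completed. The corridors and collar have small area. The total weight is thus at least $e^{-L^2(\sigma(s)+\epsilon)}$, and the heights stay within $\epsilon L$ of the plane. Applying this to a profile made of thin parallel bands of two slopes shows that $\sigma$ is convex in the interior of $\cN$.

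\emph{Continuity.} By its definition, $\sigma$ is lower semicontinuous. Given a configuration of slope $s\in\cN$, reverse the arrows on every $k$-th level line of its height function. The result has slope $(1-2/k)s$. For one of the $k$ choices, at most a fraction $1/k$ of the edges is reversed. Both the change of weight and the number of preimages are then at most $e^{\epsilon_kL^2}$, with $\epsilon_k\to0$. Hence $\limsup_k\sigma((1-2/k)s)\le\sigma(s)$. So $\sigma$ is a closed convex function on a polygon, and is therefore continuous.

\emph{The two bounds.} Cut $D$ into small squares. By Rademacher's theorem, on all but a small fraction of them $h$ is close to an affine function at the scale of the square. The definition of $\sigma$, which is uniform in $s$ by compactness and continuity, gives (i).

For (ii), round $h$ to a height function, and truncate it between the smallest and largest extensions of the boundary heights. This changes it by $o(n)$. Keep this reference configuration on the boundaries of the squares, and apply the gluing estimate in those good squares whose slope is away from $\partial\cN$. On the triangular lattice, a slope near an edge of $\cN$ fixes the state of two families of lines on all but a small fraction of their edges. The third family then goes straight through almost all nodes. Such a square has little entropy, and its weight is determined by its slope up to a small error in the exponent. The reference configuration alone suffices there.

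The last assertion follows from (i), (ii), the compactness of the set of profiles and the lower semicontinuity of $\mathcal E$.
\end{proof}

\section{The largest eigenvalue of the transfer matrix}
\label{app:bethe}

Real Bethe roots were analyzed in \cite{YY,Koz,DKKMT}. We need a small complex perturbation of that situation. As in those works, the largest eigenvalue is identified by continuity.

\begin{prop}
\label{prop:bethe}
Fix $B>0$ and assume \eqref{eq:sector}. For $(\rho,\beta,\epsilon)$ near $(\rho_0,0,0)$, equation \eqref{eq:bethe} has a solution that depends analytically on the parameters and reduces to the real solution at $\beta=\epsilon=0$. For $\epsilon\ge0$, the limit $f$ in \eqref{eq:strip} is given by \eqref{eq:f}.
\end{prop}

\begin{proof}
\emph{Positivity of the density.} If $\gamma\ge\pi/2$, then $K\le0$, and $\varrho>0$ by the Neumann series. If $\gamma<\pi/2$, let $R_\infty$ have the Fourier transform
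\[
\frac{\widehat K}{1+\widehat K}=\frac{\sinh((\frac\pi2-\gamma)\omega)}{\sinh(\frac{\pi-\gamma}2\omega)}\cdot\frac1{2\cosh\frac{\gamma\omega}2}.
\]
It is a convolution of two positive functions and has mass less than $\frac12$. On the whole line,
\[
\varrho=\frac1{2\gamma\cosh(\al x)}+R_\infty*(\varrho\,{\bf 1}_{|x|>B}),
\]
so again $\varrho>0$. Since $\partial_B\rho_0=2\varrho(B)Z$ and $\rho_0=\frac12-S(B,\gamma/2)$, the mass $\rho_0$ increases from $0$ to $\frac12$ with $B$.

\emph{The roots.} At $(\rho_0,0,0)$, equation \eqref{eq:bethe} is solved by $t=\int_0^{x(t)}\varrho$. Rescale $t$ to a fixed interval, and view the equation as an analytic equation for $x$ in complex $L^\infty$. Its linearization sends $\delta x$ to $y+K*(y{\bf 1}_{[-B,B]})$, where $y=\varrho\,\delta x$, and is invertible. The implicit function theorem gives a locally unique solution, analytic in the parameters and in the right side.

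Take $\rho=m/N$ and $\epsilon=N_1/N$. Replace the right side $t$ by the step function equal to $\big(k-\frac{m+1}2\big)/N$ on the $k$-th interval of length $1/N$. This is a uniformly small change. The left side of \eqref{eq:bethe} is a function of $x(t)$ whose derivative is close to $\varrho$, so it is injective near $[-B,B]$. The solution is therefore a step function, with distinct values $x_1,\dots,x_m$. It converges uniformly to the solution of \eqref{eq:bethe} as $N\to\infty$.

Let $v_j$ be the column rapidities, and put $z_k=\gamma/2+\ii x_k$. Exponentiating our equations gives the Bethe equations
\[
e^{N\beta}\prod_j\frac{\sin(\gamma-z_k+v_j)}{\sin(z_k-v_j)}=(-1)^{m-1}\prod_l\frac{\sin(\gamma-z_k+z_l)}{\sin(\gamma+z_k-z_l)} .
\]
By the algebraic Bethe Ansatz \cite{KBI}, the one-row transfer matrices $T(w)$ commute, and the associated Bethe vector $\Psi$ satisfies $T(w)\Psi=\Lambda(w)\Psi$, with
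\begin{equation}
\begin{split}
\Lambda(w)={}&e^{N\beta/2}\prod_j\sin(\gamma-w+v_j)\prod_k\frac{\sin(\gamma-z_k+w)}{\sin(z_k-w)}\\
&+e^{-N\beta/2}\prod_j\sin(w-v_j)\prod_k\frac{\sin(\gamma-w+z_k)}{\sin(w-z_k)} .
\end{split}
\label{eq:Lambda}
\end{equation}

\emph{This is the Perron--Frobenius eigenvalue.} Keep $N$, $N_1$ and $m$ fixed. Replace $\gamma$ by a value $\gamma'$ between $\pi/2$ and $\gamma$. For $0\le r\le1$, replace $v_j$ by $r\gamma'v_j/\gamma$ and $\beta$ by $r\beta$. Choose $B$ as a function of $\gamma'$ so that $\rho_0$ is constant. The construction above is uniform on this compact set of parameters, and gives roots that are analytic in $(\gamma',r)$.

At $(\pi/2,0)$, the vector $\Psi$ is a Slater determinant with consecutive momenta symmetric about zero. It is positive up to a nonzero factor. By analyticity $\Psi\ne0$ on a dense set of parameters, so by continuity $\Lambda(w)$ is always an eigenvalue. For $w=\gamma'w_h/\gamma$ all weights are positive and $T(w)$ is primitive, so its Perron--Frobenius eigenvalue is simple. The set of parameters where it equals $\Lambda(w)$ is thus open, closed and nonempty. Hence $\Psi$ is the Perron--Frobenius vector whenever it is nonzero. By continuity, that vector has the eigenvalue \eqref{eq:Lambda} for all $w$ and all parameters. In particular $\Lambda=\Lambda(w_d)\Lambda(w_h)(\sin\gamma)^{-N_1}$.

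\emph{The first term dominates.} Let $w\in\{w_d,w_h\}$ and $\psi=\gamma/2-w\in(0,\gamma/2)$. At $\beta=\epsilon=0$, the ratio of the second term of \eqref{eq:Lambda} to the first has modulus
\[
C^{-N}\prod_k\left|\frac{\sin(\gamma+\psi+\ii x_k)}{\sin(\gamma-\psi-\ii x_k)}\right|,\qquad C=\frac{\sin(\gamma/2+\psi)}{\sin(\gamma/2-\psi)}>1 .
\]
If $\gamma\ge\pi/2$, each factor is at most $1$. If $\gamma<\pi/2$, it is at most $\sin(\gamma+\psi)/\sin(\gamma-\psi)<C$. Since $m<N$, the ratio is exponentially small, and this persists for small $\beta$ and $\epsilon$. In the first term, the factor indexed by $k$ equals $e^{-2\pi\ii e_w(x_k)}$. Taking logarithms and letting $N\to\infty$ gives \eqref{eq:f}.
\end{proof}

\end{document}
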